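\documentclass[a4paper,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\md}{\mathrm d}
\newcommand{\uf}{\mathfrak u}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sa}{\mathsf a}
\newcommand{\sq}{\mathsf q}
\newcommand{\gph}{\mathsf g_{\mathrm{ph}}}
\renewcommand{\d}{\partial}
\renewcommand{\P}{\mathrm P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[The spectral gap of Kerr spacetimes]{The spectral gap of Kerr spacetimes:\\ Mode stability in a strip, uniformly up to extremality}
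\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Teukolsky equation on a subextremal Kerr spacetime has no quasinormal modes in a strip below the real axis whose width is a fixed multiple of the surface gravity $\kappa$. The multiple depends only on the spin of the field. It is independent of the black hole, however close to extremality, and of the frequency and the angular mode. We also show that every subextremal Kerr spacetime has quasinormal modes with damping rate less than $\kappa/2$, as conjectured by Hod. The spectral gap is therefore comparable to the Hawking temperature throughout the Kerr family.

The proof starts from the Fourier transform of the dual mode, introduced by Petersen and Vasy for real frequencies. The transformed potential is convex up to controlled errors, and this allows a boundary pairing to be carried out below the real axis, uniformly in all parameters.
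\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

That subextremal Kerr black holes have no exponentially growing Teukolsky modes was proved by Whiting \cite{Wh89} in 1989. Non-zero real frequencies were excluded by Shlapentokh-Rothman \cite{SR15} for scalar waves and by Andersson, Ma, Paganini and Whiting \cite{AMPW17} for all spins. Teixeira da Costa \cite{TdC20} treated the extremal case away from the superradiant threshold. Recently Petersen and Vasy \cite{PV26} identified Whiting's transform with the Fourier transform of a dual mode, and deduced mode stability from a boundary pairing in frequency space. See \cite{CTdC22,HK26} for other approaches and \cite{Hi26} for Kerr--de Sitter spacetimes.

These theorems confine the quasinormal frequencies to the open lower half plane. They do not say how far from the real axis the frequencies are, that is, how fast the black hole rings down. For scalar waves on a fixed subextremal Kerr spacetime, Stucker \cite{St24} excluded accumulation at zero and, using the normally hyperbolic trapping \cite{WZ11,Dy15}, at the real axis at high energy; see also \cite{GW24,St26}. This gives a resonance free strip for each black hole. It gives no control of the width near extremality, where both the red-shift and the instability of the trapping degenerate. In that limit, formal and numerical work \cite{De80,Ho08,YZZ13} predicts that infinitely many modes approach the real axis. Such zero-damped modes have been constructed rigorously for Reissner--Nordstr\"om--de Sitter spacetimes \cite{Jo22,Hi25}. Hod \cite{Ho07} conjectured that a black hole of temperature $T_H$ always has a mode with damping rate at most $\pi T_H$. For nearly extremal Kerr this is supported by asymptotic formulas \cite{Gr07,Ho22}.

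In this paper we determine the size of the gap, up to a constant factor, on the whole subextremal family. The main point is the lower bound, which says that no mode is damped much more slowly than the temperature predicts.

Let $m>0$ and $|a|<m$ be the mass and the specific angular momentum, and put
\[
 \mu(r)=r^2-2mr+a^2,\qquad r_\pm=m\pm\sqrt{m^2-a^2},\qquad \kappa=\frac{r_+-r_-}{2(r_+^2+a^2)}.
\]
The event horizon is at $r=r_+$, its surface gravity is $\kappa$, and $T_H=\kappa/2\pi$. Let $s\in\frac12\Z$ and $k\in s+\Z$. We use Boyer--Lindquist coordinates and the conventions of \cite{PV26}. Then $e^{-i\s t-ik\phi}u(r)S(\theta)$ solves the Teukolsky equation of spin $s$ if $\Lambda S=\lambda S$ and $\P u=0$, where
\begin{align}
 \Lambda&=-\frac1{\sin\theta}\d_\theta\sin\theta\,\d_\theta+\Big(a\s\sin\theta+\frac{k-s\cos\theta}{\sin\theta}\Big)^2+4sa\s\cos\theta,\label{eq:Lambda}\\
 \P&=-\d_r\mu\d_r+\frac{B(r)^2}{\mu}-4isr\s+\lambda,\label{eq:P}
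\end{align}
and $B(r)=i\big((r^2+a^2)\s+ak\big)+(r-m)s$. The cases $|s|=0,1,2$ describe scalar, electromagnetic and gravitational waves. Regularity on the sphere is equivalent to the boundedness of $S$. Let $H$ be a primitive of $B/\mu$.

\begin{definition}[Quasinormal frequencies]\label{def:QNM}
Let $\Re\s\ne0$. A solution $u\neq0$ of $\P u=0$ is a \emph{radial quasinormal mode} if
\begin{enumerate}
\item $e^Hu$ extends holomorphically to a neighborhood of $r_+$;
\item the analytic continuation of $u$ from $(r_+,\infty)$ is bounded as $r\to\infty$ along the ray $r_++i\,\mathrm{sign}(\Re\s)\R_+$.
\end{enumerate}
We call $\s$ a \emph{quasinormal frequency of spin $s$} if such a $u$ exists for some $k$ and $\lambda$ for which $\Lambda S=\lambda S$ has a bounded solution $S\ne0$.
\end{definition}

\begin{remark}
Condition (2) is the outgoing condition in its complex scaled form. It selects the solution that is asymptotic to $e^{i\s r}$ times a power of $r$, continued analytically from $\Im\s>0$. This continuation has a logarithmic branch point at $\s=0$, and we place the cut on the negative imaginary axis as usual.
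\end{remark}

Our main result is the following.

\begin{thm}[Mode stability in a strip]\label{thm:main}
For every $s\in\frac12\Z$ there is a constant $c_s>0$ such that, for all $m>0$ and all $|a|<m$, there is no quasinormal frequency of spin $s$ with
\[
 -c_s\kappa<\Im\s<0.
\]
\end{thm}

The width of the strip has the optimal order, by the next theorem. Let $r_0\in(m,3m]$ be the radius of the prograde circular photon orbit, given by $2|a|\sqrt m=\sqrt{r_0}\,(3m-r_0)$, and put
\[
 \gph=\frac{\sqrt3\,(r_0-m)}{2r_0(r_0+3m)}.
\]

\begin{thm}[Hod's bound]\label{thm:hod}
For all $s\in\frac12\Z$, $m>0$ and $|a|<m$ there is a sequence of quasinormal frequencies of spin $s$ with $\Im\s\to-\gph$. Moreover $\gph<\kappa/2$.
\end{thm}

The infimum $\mathsf g_s(m,a)$ of $|\Im\s|$ over the quasinormal frequencies in the lower half plane therefore satisfies
\[
 2\pi c_s\,T_H\le \mathsf g_s(m,a)<\pi T_H .
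\]
Theorem~\ref{thm:hod} is the easier half. The value $\gph$ is the one predicted by the eikonal approximation \cite{Ma85}, and the modes are barrier top resonances of the kind constructed in \cite{SZ97,Dy12}. To our knowledge Theorem~\ref{thm:main} is new even for $s=0$. Its proof is by contradiction and gives no numerical value for $c_s$.

By scaling we take $m=1$ from now on. The angular equation enters Theorem~\ref{thm:main} only through the existence of a number $T\ge0$ with
\begin{equation}\label{eq:ang}
\begin{gathered}
 \Re\lambda\ge T^2-C_0|\s|,\qquad |\Im\lambda|\le C_0|\Im\s|(T+1),\\
 |k|\le T+|a\s|+C_0,
\end{gathered}
\end{equation}
where $C_0$ depends only on $s$; see Lemma~\ref{le:ang}. It thus suffices to prove:

\begin{thm}[The ODE version]\label{thm:ODE}
Given $s\in\frac12\Z$ and $C_0>0$, there is $c>0$ with the following property. If $|a|<1$, $\Re\s\ne0$, $-c\kappa<\Im\s<0$, and $k\in\R$ and $\lambda\in\mathbb C$ satisfy \eqref{eq:ang} for some $T\geq0$, then there is no radial quasinormal mode.
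\end{thm}

The proof proceeds as follows. In Section~\ref{sec:Fourier} we extend the Fourier transform of \cite{PV26} to complex frequencies, and obtain a Schr\"odinger equation on the line. In Section~\ref{sec:potential} we split its potential into a convex part and errors, and sort the possible degenerations of the parameters into four cases. In Section~\ref{sec:prop} we carry the outgoing conditions in from the two ends. The boundary pairing in Section~\ref{sec:pairing} then excludes each of the four cases. Theorem~\ref{thm:hod} is proved in Section~\ref{sec:photon}.

\section{A sketch of the argument}

This section is only a guide, and the proofs do not depend on it. The transformed mode solves $\psi''+Q\psi=0$ on the line and is outgoing at both ends. For real $\s$ the potential is real and the flux $\Im(\bar\psi\psi')$ is constant. It is negative at one end and positive at the other, so $\psi=0$. This is the argument of Whiting and of \cite{PV26}.

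For $\Im\s<0$ the imaginary part of $Q$ amplifies the wave, and we have to show that the losses through the ends still dominate. This is not a small perturbation, since the total amplification along the line is infinite. Moreover the frequency, the angular numbers and $1/\kappa$ may all be large, at unrelated rates.

What makes a uniform treatment possible is that, in the variable $y=e^x$, the real part of $Q$ is essentially
\[
 U(y)=Ay^2+by+q+\frac L{1+y},\qquad A>0,\quad L\ge0,
\]
a convex function. There is thus at most one barrier. The imaginary part is essentially of size $\eta\sqrt A(1+y)$, where $\eta$ is comparable to $|\Im\s|/\kappa$. Since $U''\geq 2A$, the amplification on either side of the barrier is only a power with exponent $O(\eta)$. The decay of the WKB error beats such a power.

It remains to connect the two sides. If the barrier is thick, $|\psi|^2$ is convex under it, but increases on entering it from either side, which is impossible. If the barrier is thin, the flux is almost conserved across it. The remaining possibility is a long plateau on which $Q\approx q$. This is the near-horizon region of a nearly extremal black hole, at frequencies close to the superradiant threshold, and it occurs for arbitrarily large angular numbers. There the amplification is concentrated at one end of the plateau, which lets us close the pairing.

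\section{The Fourier transform of the radial ODE}\label{sec:Fourier}

Complex conjugation maps $(\s,k,\lambda)$ to $(-\bar\s,-k,\bar\lambda)$ and preserves Definition~\ref{def:QNM}(1),(2) and \eqref{eq:ang}. We may therefore assume $\Re\s>0$. Put
\[
 \e=\sqrt{1-a^2},\qquad \nu=2\s,\qquad \gamma=-\Im\nu .
\]
Then $\kappa=\e/(2r_+)\in[\e/4,\e/2)$. Throughout the paper we assume
\begin{equation}\label{eq:strip}
 \Re\s>0,\qquad -\kappa/2<\Im\s<0,\qquad\text{so that}\quad 0<\gamma<\e/2 .
\end{equation}

The function $e^{-2H}$ is $(r-r_+)^\alpha$ times a non-vanishing holomorphic function near $r_+$, where
\[
 \alpha=-\frac i\e\big((1+\e)\nu+ak\big)-s,\qquad \Re\alpha=\frac{\Im\s}\kappa-s .
\]
By \eqref{eq:strip}, $\alpha\notin\Z$. The equation for $e^Hu$ has the exponents $0$ and $-\alpha$ at $r_+$. So there is a unique solution $u$ of $\P u=0$ for which $e^Hu$ is holomorphic at $r_+$ with value $1$. Following \cite{PV26} we pass to the dual mode $\uf=e^{-H}u$. It solves
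\begin{equation}\label{eq:dual}
 \big(-\d_r\mu\d_r-\d_rB-B\d_r-4isr\s+\lambda\big)\uf=0 .
\end{equation}
By the theory of irregular singular points \cite[Chapter 7]{Ol97}, along $r_++i\R_+$ we have
\begin{equation}\label{eq:inout}
 \uf=A_{\rm in}e^{-i\nu r}r^{-1-2i\nu}\big(1+O(r^{-1})\big)+A_{\rm out}r^{-1-2s}\big(1+O(r^{-1})\big).
\end{equation}
The expansions may be differentiated, and $u$ is a radial quasinormal mode if and only if $A_{\rm in}=0$.

Let $\mathcal C$ be the contour which descends along the ray $r_++i\R_+$, encircles $r_+$ once, and returns along the ray. For $\Re\zeta>\Re\nu$ and $\Re\tau>0$ define
\[
 f(\zeta)=\int_{\mathcal C}e^{i\zeta r}\uf(r)\,\md r,\qquad
 \psi(\tau)=\tau^{-i\nu}e^{-i\tau}(\nu+\tau)^{\frac12-s}f(\nu+\tau).
\]
We write $D=\tau\d_\tau$.

\begin{prop}\label{prop:transform}
Assume \eqref{eq:strip}.
\begin{enumerate}
\item[(i)] We have $D^2\psi+Q\psi=0$, where, with $w=\tau/(\tau+\nu)$,
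\begin{equation}\label{eq:Q}
 Q=\nu^2+2(\nu+ak)\tau+\e^2\tau^2-(\lambda+\tfrac12)w-(s^2-\tfrac14)w^2 .
\end{equation}
\item[(ii)] As $\tau\to+\infty$, $\psi=e^{i\e\tau}\tau^{i(\nu+ak)/\e-1/2}\big(c+O(\tau^{-1})\big)$ with $c\neq0$, and this may be differentiated.
\item[(iii)] $u$ is a radial quasinormal mode if and only if $\tau^{i\nu}\psi$ is holomorphic at $\tau=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The algebra in (i) is that of \cite[Section 4]{PV26}, with $\zeta=-\xi$. Integration by parts on $\mathcal C$ produces no boundary terms, so $\d_r$ becomes $-i\zeta$ and $r$ becomes $-i\d_\zeta$. Write $\d=\d_\zeta$ and $\tau=\zeta-\nu$. Then \eqref{eq:dual} turns into
\[
 \big(-\d\zeta\tau\d+2i\zeta\d\zeta+s(\tau\d+\d\tau)-2is\zeta+a^2\zeta\tau-2ak\zeta+\lambda\big)f=0 .
\]
Conjugation by $\zeta^s$ replaces the terms $s(\tau\d+\d\tau)-2is\zeta$ by $s^2\tau/\zeta$. Conjugation by $e^{i\tau}\tau^{i\nu}$, whose logarithmic derivative is $i\zeta/\tau$, replaces $2i\zeta\d\zeta$ by $-\zeta^3/\tau$. Thus $v=\zeta^{-1/2}\psi$ satisfies
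\[
 \zeta^{-1}D(\zeta Dv)+\big(\zeta^2-a^2\tau^2+2ak\tau-s^2w^2-\lambda w\big)v=0 .
\]
Since $\zeta^{-1/2}D^2\zeta^{1/2}=w/2-w^2/4$, this is (i).

Near $r_+$, $\uf$ is $(r-r_+)^\alpha$ times a non-vanishing holomorphic function. Watson's lemma for loop integrals gives an expansion $f\sim e^{i\zeta r_+}\zeta^{-\alpha-1}\sum_jc_j\zeta^{-j}$ in a sector around $\R_+$. Here $c_0$ is a non-zero multiple of $1/\Gamma(-\alpha)$, so $c_0\neq0$. This gives (ii).

If $A_{\rm in}=0$, then $f$ is holomorphic in $\Re\zeta>0$, which contains $\nu$. Suppose $A_{\rm in}\neq0$. The values of $\uf$ on the two rays of $\mathcal C$ differ by the factor $e^{2\pi i\alpha}\ne1$. So \eqref{eq:inout} gives $f'(\nu+\tau)=c'\,\Gamma(1-2i\nu)\tau^{-1+2i\nu}+O(1)$ as $\tau\downarrow0$, with $c'\neq0$. This is unbounded, as $2\gamma<1$. This proves (iii).
\end{proof}

We will use two identities for real $\tau$. With $\cJ=\Im(\bar\psi D\psi)$,
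\begin{equation}\label{eq:identities}
 D\cJ=-(\Im Q)|\psi|^2,\qquad D^2|\psi|^2=2|D\psi|^2-2(\Re Q)|\psi|^2 .
\end{equation}

\section{The structure of the potential}\label{sec:potential}

\begin{lemma}\label{le:ang}
If $|\Im\s|\le1$ and $\Lambda S=\lambda S$ has a bounded solution $S\ne0$, then \eqref{eq:ang} holds with $C_0=4|s|+2$.
\end{lemma}

\begin{proof}
Normalize $S$ in $L^2(\sin\theta\,\md\theta)$. Put $h=a\Re\s\sin\theta+(k-s\cos\theta)/\sin\theta$ and $T=\|hS\|$. Integration by parts gives
\[
 \lambda=\|\d_\theta S\|^2+\int_0^\pi\big((h+ia\Im\s\sin\theta)^2+4sa\s\cos\theta\big)|S|^2\sin\theta\,\md\theta .
\]
The real and imaginary parts give the first two inequalities. The third follows from $|h|\ge|h|\sin\theta\ge|k|-|s|-|a\s|$.
\end{proof}

Suppose now that Theorem~\ref{thm:ODE} fails. Then there is a sequence of parameters $(a,\s,k,\lambda)$ satisfying \eqref{eq:ang} and \eqref{eq:strip}, each with a radial quasinormal mode, such that
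\[
 \eta:=\gamma/\e\to0 .
\]
We fix this sequence until the end of Section~\ref{sec:pairing} and suppress its index. Limits and $o(1)$ refer to the sequence, and statements are meant for large indices. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are independent of the index. We pass to subsequences freely, so that every bounded quantity converges. Put
\begin{gather*}
 \varrho=|\nu|,\qquad y=\tau/\varrho=e^x,\qquad \lambda_1=\Re\lambda,\qquad N=1+|\lambda_1|,\\
 A=\e^2\varrho^2,\qquad b=2\varrho(\varrho+ak).
\end{gather*}
Then $D=\d_x$, and $\gamma\varrho=\eta\sqrt A$. By \eqref{eq:ang},
\begin{equation}\label{eq:ang2}
 \lambda_1\ge-C_0\varrho,\qquad |k|\lesssim\sqrt N+\varrho,\qquad |\Im\lambda|\lesssim\gamma(\sqrt N+\varrho).
\end{equation}

Let $Q_0$ be the real potential obtained from \eqref{eq:Q} by replacing $\nu$ by $\varrho$ and $\lambda$ by $\lambda_1$. Let $G=Q-Q_0$. Since $\Re\nu>0$, we have $|\nu-\varrho|\lesssim\gamma$ and $|y+\nu/\varrho|\gtrsim1+y$. Hence $w-y/(1+y)$ and its $D$-derivatives are $O(\gamma\varrho^{-1}y(1+y)^{-2})$. Together with \eqref{eq:ang2} this gives, for $j=0,1,2$,
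\begin{equation}\label{eq:G}
 |D^jG|\lesssim\gamma\varrho\,(y+\delta_{j0})+\gamma\sqrt N\frac y{1+y}+\frac{\gamma N}\varrho\frac y{(1+y)^2}.
\end{equation}
In particular,
\begin{equation}\label{eq:G2}
 |D^jG|\lesssim\eta\sqrt A\,(y+\delta_{j0})\qquad\text{if $N\lesssim\varrho^2$, or if $y\gtrsim\sqrt N/\varrho$}.
\end{equation}

When $\lambda_1$ is bounded below, we write $Q_0=U+V$ with
\begin{equation}\label{eq:U}
 U=Ay^2+by+q+\frac L{1+y},\qquad q=\varrho^2-\lambda_1-s^2-\tfrac14,\qquad L=\max(\lambda_1,0).
\end{equation}
The remainder $V=(\lambda_1-L+2s^2)(1+y)^{-1}-(s^2-\frac14)(1+y)^{-2}$ is real, and
\begin{equation}\label{eq:V}
 |V|\lesssim(1+y)^{-1},\qquad |DV|+|D^2V|\lesssim y(1+y)^{-2}.
\end{equation}
Primes on $U$ denote derivatives in $y$. The function $U''=2A+2L(1+y)^{-3}$ is positive and changes by a bounded factor when $1+y$ doubles. Wherever \eqref{eq:G2} holds we have, for a suitable $C$,
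\begin{equation}\label{eq:majorant}
 \Re Q\le\tilde U:=U+\frac C{1+y}+C\eta\sqrt A\,(1+y).
\end{equation}
The function $\tilde U$ is convex in $y$. So $\Re Q<0$ on any such interval at whose endpoints $\tilde U<0$.

\begin{lemma}[The four cases]\label{le:cases}
Along a subsequence one of the following holds.
\begin{enumerate}
\item[(E)] $\varrho^2/N\to0$.
\item[(N)] $N\lesssim\varrho^2\to\infty$, and $Q_0\gtrsim\varrho^2(1+y)$ for all $y>0$.
\item[(P)] $N\lesssim\varrho^2$, and $|q|+(|b|+\sqrt A)(1+L)$ is bounded.
\item[(T)] $L\asymp N\asymp\varrho^2\to\infty$, the minimum of $U$ is attained at a point $y_0\gtrsim1$, and
\begin{equation}\label{eq:nonplateau}
 |U|+y|U'|+y^2U''\to\infty\quad\text{at every sequence of points }y\gtrsim1 .
\end{equation}
\end{enumerate}
In the cases {\rm(E)}, {\rm(P)} and {\rm(T)}, $\lambda_1$ is bounded below.
\end{lemma}

\begin{proof}
In case (E), either $N\to\infty$ and then $\lambda_1\to+\infty$ by \eqref{eq:ang2}, or $N$ is bounded. Assume that (E) fails, so that $1\le N\lesssim\varrho^2$ and $|b|\lesssim\varrho^2$. If $\varrho$ is bounded, we are in case (P). So let $\varrho\to\infty$.

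Suppose $\lambda_1\le\varrho^2/100$. Then \eqref{eq:ang} gives $|k|\le(\frac1{10}+\frac12+o(1))\varrho$, so $b\ge\frac34\varrho^2$. Hence $Q_0\ge\varrho^2(1+y)/2$, which is (N).

Otherwise $L=\lambda_1\asymp\varrho^2$. Then $U(0)=\varrho^2+O(1)$ and $|U'|\lesssim\varrho^2$ on $[0,1]$. Let $y_0$ minimize $U$ on $[0,\infty)$. If $y_0\to0$, then $U(y_0)\ge\varrho^2/2$, and $U''\gtrsim\varrho^2(1+y)^{-3}$ gives (N) again.

Finally let $y_0\gtrsim1$, and suppose that \eqref{eq:nonplateau} fails along a subsequence of points $y\gtrsim1$. The bound on $y^2U''$ gives $\sqrt A\lesssim1/y$ and $L\lesssim y$. The bound on $yU'$ then gives $|b|\lesssim1/y$, and the bound on $U$ gives $|q|\lesssim1$. This is (P).
\end{proof}

\section{Propagation of the outgoing conditions}\label{sec:prop}

We begin with a version of the Liouville--Green approximation \cite[Chapter 6]{Ol97} which allows for amplification. It uses only \eqref{eq:strip}.

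\begin{lemma}\label{le:LG}
Let $I=[x_1,\infty)$, with upper signs below, or $I=(-\infty,x_1]$, with lower signs. Let $\psi\ne0$ solve $D^2\psi+Q\psi=0$. In the first case assume that $\psi$ satisfies Proposition~\ref{prop:transform}(ii), and in the second that $\tau^{i\nu}\psi$ is holomorphic at $0$. Suppose $\Re Q>0$ on $I$, and put
\[
 \cG(x)=\exp\Big(2\Big|\int_{x_1}^x|\Im\sqrt Q|\Big|\Big),\qquad
 \cE=\int_I\Big(\frac{|D^2Q|}{|Q|^{3/2}}+\frac{|DQ|^2}{|Q|^{5/2}}\Big)\cG\,\md x .
\]
There are absolute constants $\delta_0$ and $C$ such that, if $\cE\le\delta_0$, then
\[
 \big|D\psi/\psi\mp i\sqrt Q\big|\le C\cE|Q|^{1/2}\quad\text{at }x_1 .
\]
\end{lemma}

\begin{proof}
Take the upper signs. Put $v=\sqrt Q$ and
\[
 \chi=\frac{D\psi}\psi-iv+\frac{Dv}{2v},\qquad \beta=\frac\chi{\chi+2iv},\qquad \Upsilon=\frac{3(Dv)^2}{4v^2}-\frac{D^2v}{2v}.
\]
The Riccati equation for $D\psi/\psi$ becomes
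\[
 D\beta=-2iv\beta+\frac{i\Upsilon}{2v}(1-\beta)^2 .
\]
Hence $D(\cG|\beta|)\ge-2\cG|\Upsilon/v|$ as long as $|\beta|\le1$. As $\tau\to\infty$ we have $\beta=O(\tau^{-2})$ and $\cG=O(\tau^{2\gamma/\e})$, so $\cG\beta\to0$. Integrating from infinity, a continuity argument gives $|\beta|\le C\cE$ on $I$. Also $Dv/v^2=O(\cE)$, since it vanishes at infinity and its derivative is bounded by a multiple of the integrand of $\cE$. The claim follows. For the lower signs, reverse $x$ and use that $\beta=O(\tau)$ and $\cG=O(\tau^{-2\gamma})$ as $\tau\to0$.
\end{proof}

We return to our sequence. The next lemma is where the convexity, and the choice $\Im\s=o(\kappa)$, are used.

\begin{lemma}[Propagation from the ends]\label{le:ends}
Let $y_*\gtrsim1$, and let $J=(y_*,\infty)$, with upper signs, or $J=(0,y_*)$, with lower signs. Put $d=|y-y_*|$ and $\omega=\max(y,y_*)/d$. Suppose that $U$ increases with $d$ on $J$, and that for some $\sa>0$
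\begin{equation}\label{eq:side}
 U\gtrsim\sa^2d^2,\qquad |D^jG|\lesssim\eta\sa\,(y+\delta_{j0})\quad\text{on }J,\quad j=0,1,2 .
\end{equation}
There is a constant $R$, depending only on the implied constants, such that
\[
 \big|D\psi/\psi\mp i\sqrt U\big|\le\tfrac1{10}\sqrt U
\]
at every point $y_1\in J$ at which $\sqrt U\ge R\omega$.
\end{lemma}

With $\sa=\sqrt A$, the first bound in \eqref{eq:side} holds as soon as $U(y_*)\ge0$, because $U''\ge2A$. The second is then \eqref{eq:G2}.

\begin{proof}
Let $I$ be the part of $J$ beyond $y_1$, and put $h=\sqrt{U(y_1)}$. On $I$ we have $U\geq h^2$ and $1\le\omega\le h/R$.

Given $y\in J$, consider the interval of length $\ell=\frac12\min(1+y,d)$ from $y$ towards $y_*$, with midpoint $\tilde y$. On it $U''\asymp U''(y)$. Since $|U'|$ increases with $d$, we get $\ell U''(y)\lesssim|U'(\tilde y)|$. Hence $|U'(y)|\asymp|U'(\tilde y)|$ and $\ell|U'(y)|\lesssim U(y)$. As $y/\ell\lesssim\omega$, it follows that
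\begin{equation}\label{eq:DU}
 |DU|\lesssim\omega U,\qquad |D^2U|\lesssim\omega|DU| .
\end{equation}
Next, $\sa(1+y)\lesssim\sa d\omega\lesssim\omega\sqrt U\le U/R$ on $I$. Thus $Q=U(1+O(R^{-2})+o(1))$, and since $V$ is real,
\[
 |\Im\sqrt Q|\lesssim\eta\sa(1+y)/\sqrt U .
\]

Put $y_c=\min(1,y_*/2)\gtrsim1$. On $y\ge y_c$ we use $\sqrt U\gtrsim h+\sa d$. The contribution of this region to $\log\cG$ is
\[
 \lesssim\eta\int\frac{\sa\,\md y}{h+\sa d}\lesssim\eta\log(1+\sa d/h)\lesssim\eta\big(1+\log(U/h^2)\big).
\]
On $y\le y_c$ we have $\sqrt U\gtrsim\sa$, so $|\Im\sqrt Q|\lesssim\eta$. Since $\eta\to0$, we conclude that
\[
 \cG\lesssim(U/h^2)^{1/4}(1+1/y)^{1/2}.
\]
Using also \eqref{eq:V}, \eqref{eq:side} and \eqref{eq:DU},
\[
 \cE\lesssim h^{-1/2}\int_IU^{-5/4}\Big(\frac hR|U'|+\frac1{(1+y)^2}+\sa\Big)(1+1/y)^{1/2}\,\md y .
\]
On $y\ge y_c$ the three terms contribute $O(R^{-1})$, $O(h^{-3})$ and $O(h^{-2})$. On $y\le y_c$ we have $\ell\gtrsim1$, so $|U'|\lesssim U$ and $\sa\lesssim\sqrt U$, and the contribution is $O(R^{-1})$. Thus $\cE\lesssim R^{-1}$, and Lemma~\ref{le:LG} applies for large $R$.
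\end{proof}

\begin{remark}\label{rmk:rescale}
Besides its hypotheses, the proof used only \eqref{eq:V}, in the weaker form with $|V|\lesssim1$, and the doubling property of $U''$. If $y_1^{\,0}\to0$ is a scale, these properties also hold in the variable $Y=y/y_1^{\,0}$ on bounded ranges of $Y$. So Lemma~\ref{le:ends}, and Lemma~\ref{le:turning} below, may be applied in that variable with $J=(0,Y_*)$ and $Y_*\asymp1$.
\end{remark}

For bounded frequencies we use the Frobenius expansion at the left end instead.

\begin{lemma}\label{le:frob}
Let $\varrho\lesssim1$, and put $\hat y=\tau/\nu$. If $N|\hat y|$ is smaller than a fixed constant, then
\[
 \frac{D\psi}\psi=-i\nu+\frac{\lambda+\frac12}{1-2i\nu}\,\hat y+O\big(N^2|\hat y|^2+\varrho\sqrt N|\hat y|\big)=-i\nu+O(N|\hat y|).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:ang2}, $\nu^2-Q=(\lambda+\frac12)\hat y+O(N|\hat y|^2+\varrho\sqrt N|\hat y|)$. The holomorphic function $\varphi=\tau^{i\nu}\psi$ solves $D^2\varphi-2i\nu D\varphi=(\nu^2-Q)\varphi$, so
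\[
 D\varphi(\tau)=\int_0^1t^{-2i\nu-1}\big((\nu^2-Q)\varphi\big)(t\tau)\,\md t .
\]
As $\gamma\to0$, this gives $\varphi=\varphi(0)(1+O(N|\hat y|))$, and in particular $\varphi(0)\ne0$. Inserting this into the integral proves the claim.
\end{proof}

We will repeatedly translate and dilate $x$ so that the rescaled potential converges locally uniformly to a real function $Q_\infty$. If the Cauchy data of $\psi$ are normalized at one point, a subsequence converges in $C^1_{\rm loc}$ to a solution $\varphi\ne0$ of $\ddot\varphi+Q_\infty\varphi=0$. We call $\varphi$ the \emph{limit solution}. Its flux $\Im(\bar\varphi\dot\varphi)$ is constant.

\begin{lemma}\label{le:growth}
Suppose $Q_\infty\le-c<0$ on a half line. Then one of the following holds.
\begin{enumerate}
\item There are points arbitrarily far out on the half line at which $|\varphi|^2$ has a positive derivative in the outward direction.
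\item The function $|\dot\varphi|^2+|Q_\infty||\varphi|^2$ is integrable on the half line, and the flux of $\varphi$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The second derivative of $|\varphi|^2$ is $2|\dot\varphi|^2+2|Q_\infty||\varphi|^2$. If the outward first derivative is eventually non-positive, this is integrable. Then the constant flux is integrable too, and hence zero.
\end{proof}

\begin{lemma}[Turning points]\label{le:turning}
In the setting of Lemma~\ref{le:ends}, suppose that $U(y_*)=0$ and that the bound for $G$ in \eqref{eq:side} also holds for $y\asymp y_*$. Put $p=y_*|U'(y_*)|$, and suppose that
\[
 p\to\infty,\qquad y_*^2U''(y_*)=o(p^{4/3}),\qquad \sa y_*\lesssim p^{2/3}.
\]
Then there is a point $y=y_*(1+O(p^{-1/3}))$ outside $J$ at which $U\le-p^{2/3}/2$ and at which $|\psi|^2$ has a positive derivative in the direction away from $J$. If $\sa=\sqrt A$, then $\tilde U<0$ at this point.
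\end{lemma}

Note that for $\sa=\sqrt A$ the third assumption follows from the second.

\begin{proof}
Let $t=\pm p^{1/3}(x-\log y_*)$, so that $t>0$ on $J$. The assumptions give $Q/p^{2/3}\to t$ and $U/p^{2/3}\to t$ locally uniformly. At a fixed $t>0$ we have $\sqrt U/\omega\to t^{3/2}$. So Lemma~\ref{le:ends} applies at a large fixed $t$, and the limit solution has non-zero flux. Lemma~\ref{le:growth} provides the required point in $t<-1$. There $\tilde U-U=o(p^{2/3})$ if $\sa=\sqrt A$.
\end{proof}

\section{The boundary pairing in frequency space}\label{sec:pairing}

We now exclude the four cases of Lemma~\ref{le:cases}.

\begin{prop}[No trapping]\label{prop:N}
Case {\rm(N)} does not occur.
\end{prop}

\begin{proof}
We have $Ay^2\le Q_0+C\varrho^2(1+y)\lesssim Q_0$, and so $\sqrt A(1+y)\lesssim\sqrt{Q_0}$. By \eqref{eq:G2}, $Q=Q_0(1+o(1))$ and $|\Im\sqrt Q|\lesssim\eta$. Moreover $|DQ|+|D^2Q|\lesssim Q_0\min(1,y)$. On both half lines ending at $x_1=0$ we therefore have
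\[
 \cE\lesssim\int_\R\frac{\min(1,y)}{\varrho\sqrt{1+y}}\,e^{|x|/4}\,\md x\lesssim\varrho^{-1}.
\]
By Lemma~\ref{le:LG}, $D\psi/\psi$ at $x=0$ equals both $i\sqrt Q(1+o(1))$ and $-i\sqrt Q(1+o(1))$. This is a contradiction.
\end{proof}

\begin{prop}[Trapping]\label{prop:T}
Case {\rm(T)} does not occur.
\end{prop}

\begin{proof}
Here \eqref{eq:G2} holds everywhere, and we take $\sa=\sqrt A$. Put $c_0=y_0^2U''(y_0)$. By \eqref{eq:nonplateau}, $|U(y_0)|+c_0\to\infty$.

\emph{A thin barrier.} Suppose $U(y_0)\ge-C\sqrt{c_0}$. Let $M=\max(|U(y_0)|^{1/2},c_0^{1/4})\to\infty$ and $t=M(x-\log y_0)$. Near $y_0$ we have $|G|\lesssim\eta\sqrt{c_0}=o(M^2)$. So $Q/M^2$ and $U/M^2$ converge locally uniformly to $u_0+u_2t^2$, where either $u_2>0$, or $u_2=0$ and $u_0=1$. Fix a large $t_1$. Apply Lemma~\ref{le:ends} on each side, with $y_*$ at $t=\pm t_1/2$ and $y_1$ at $t=\pm t_1$. This is allowed, since there $\sqrt U\ge M/2$ and $\omega\le3M/t_1$. The limit solution, normalized at $-t_1$, has negative flux at $-t_1$ and non-negative flux at $t_1$. This is a contradiction.

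\emph{A thick barrier.} Otherwise $U(y_0)/\sqrt{c_0}\to-\infty$, and so $U(y_0)\to-\infty$. Then $U$ has two zeros $y_L<y_0<y_R$. We have $y_L\gtrsim1$, since $U(0)=\varrho^2+O(1)$ and $|U'|\lesssim\varrho^2$ on $[0,1]$. Let $y_*$ be either zero, and put $p=y_*|U'(y_*)|$ and $\vartheta=\min(1,|y_*-y_0|/y_*)$.

If $\vartheta\gtrsim1$, then $y_*^2U''(y_*)\lesssim p$ by the doubling property, and $p\to\infty$ by \eqref{eq:nonplateau}. If $\vartheta\to0$, then $p\asymp c_0\vartheta$ and $|U(y_0)|\asymp c_0\vartheta^2$. Hence $\vartheta^3p\asymp U(y_0)^2/c_0\to\infty$, and $y_*^2U''(y_*)\asymp p/\vartheta=o(p^{4/3})$.

In both cases Lemma~\ref{le:turning} applies, and $p^{-1/3}=o(\vartheta)$. We obtain points $y^\sharp<y_0<y^\flat$ at which $\tilde U<0$, with $D|\psi|^2>0$ at $y^\sharp$ and $D|\psi|^2<0$ at $y^\flat$. Between them $\Re Q<0$ by \eqref{eq:majorant}. So $|\psi|^2$ is convex in $x$ there by \eqref{eq:identities}, a contradiction.
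\end{proof}

The next case contains the near-horizon region, and also all sequences for which $\varrho\asymp1$ and $N$ is bounded.

\begin{prop}[The plateau]\label{prop:P}
Case {\rm(P)} does not occur.
\end{prop}

\begin{proof}
Again \eqref{eq:G2} holds everywhere, $\sa=\sqrt A$, and $\varrho\gtrsim1$. Write $M=|\psi|+|D\psi|$, and let $M_\pm$ be its values at the points $y_\pm=e^{x_\pm}$ chosen below.

\emph{Step 1: the left end.} Put $y_-=\delta(1+L)$, with a small constant $\delta>0$. If $\varrho$ is bounded, so is $N$, and Lemma~\ref{le:frob} gives $D\psi/\psi=-i\varrho+O(\delta)$ at $y_-$. If $\varrho\to\infty$, then $L\to\infty$, as $q$ is bounded. On $(0,2y_-]$ we then have
\[
 U\ge\frac L{1+y}-C\ge\frac1{4\delta},\qquad (1+y)U'\le C-\frac L{1+y}<0 .
\]
So Lemma~\ref{le:ends} applies at $y_-$ with $y_*=2y_-$, and $U(y_-)$ is bounded. In both cases
\begin{equation}\label{eq:leftflux}
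 \cJ(x_-)\le-cM_-^2 .
\end{equation}

\emph{Step 2: the right end.} If $b\ge-C\sqrt A$, put $y_+=2K/(|b|+\sqrt A)$, with a large constant $K$. For $y\ge y_+/2$, both $U$ and $yU'$ are at least $K-C$. Also $U(y_+)$ is bounded. Lemma~\ref{le:ends} with $y_*=y_+/2$ gives
\begin{equation}\label{eq:rightflux}
 \cJ(x_+)\ge cM_+^2 .
\end{equation}
Otherwise $b/\sqrt A\to-\infty$, and we put $y_+=1/|b|$. For small $\delta$ we have $y_-<y_+$ in both cases.

\emph{Step 3: the pairing.} Let $d(x)$ be the distance from $x\in[x_-,x_+]$ to the nearer endpoint. By \eqref{eq:G2}, \eqref{eq:U} and \eqref{eq:V},
\[
 |Q-q|\lesssim\frac{y_-}y+\frac y{y_+}\lesssim e^{-d},\qquad |\Im Q|\lesssim\eta\frac y{y_+}\leq\eta e^{-d}.
\]
We claim that
\begin{equation}\label{eq:apriori}
 M\lesssim e^{d/4}(M_-+M_+).
\end{equation}
If $q\ge-1/100$, the fundamental matrix of $D^2+q$ over a distance $t$ is $O(e^{t/4})$. Then \eqref{eq:apriori} follows from Duhamel's formula and Gr\"onwall's inequality, starting at the nearer endpoint. If $q<-1/100$, there is a constant $T_0$ such that $\Re Q<0$ where $d\ge T_0$. Then $M\lesssim M_-+M_+$ where $d\le T_0$, and $|\psi|^2$ is convex on the rest. This bounds $\psi$, and the equation bounds $D\psi$. So \eqref{eq:apriori} holds.

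By \eqref{eq:identities} and \eqref{eq:apriori},
\begin{equation}\label{eq:pairing}
 |\cJ(x_+)-\cJ(x_-)|\lesssim\eta\,(M_-+M_+)^2,
\end{equation}
whatever the length of the plateau. If $b\ge-C\sqrt A$, this contradicts \eqref{eq:leftflux} and \eqref{eq:rightflux}.

\emph{Step 4: a barrier after the plateau.} Let $b/\sqrt A\to-\infty$. The largest zero of $U$ is $y_R=(1+o(1))|b|/A$. There $p\asymp b^2/A\to\infty$ and $y_R^2U''\lesssim p$. Lemma~\ref{le:turning} gives a point $y^\flat\asymp y_R$ at which $\tilde U<0$ and $D|\psi|^2<0$. Note that $y^\flat/y_+\to\infty$.

Put $t=x-x_+$. For $t$ in compact subsets of $[x_--x_+,\infty)$,
\[
 Q=q-e^t+\frac L{1+y}+V+o(1),\qquad \frac L{1+y}+|V|\lesssim\frac{y_-}y .
\]
The same holds for $\tilde U$ with $C/(1+y)$ in place of $V$. Thus $\tilde U<0$ at a large fixed $t_0$. By \eqref{eq:majorant}, $|\psi|^2$ is convex between $t_0$ and $y^\flat$, and therefore decreasing.

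Normalize $M_+=1$. A subsequence of $Q$ converges locally uniformly on $t\ge0$ to a real $Q_\infty\le C-e^t$. The limit solution $\varphi$ has non-increasing modulus on $[t_0,\infty)$, so alternative (2) of Lemma~\ref{le:growth} holds. Hence $\cJ(x_+)\to0$. Now \eqref{eq:leftflux} and \eqref{eq:pairing} force $M_-\to0$. It follows that $x_+-x_-\to\infty$, and so $Q_\infty=q-e^t$ on all of $\R$.

Consider $F=|D\psi|^2+q|\psi|^2$. By \eqref{eq:apriori}, $|DF|\lesssim|Q-q|M^2\lesssim e^{-d/2}$. For fixed $T_1>0$ we have $F(x_-+T_1)\to0$, since $M_-\to0$. Integrating $DF$ from $x_-+T_1$ to $x_+-T_1$ and passing to the limit gives
\begin{equation}\label{eq:Fsmall}
 \big(|\dot\varphi|^2+q|\varphi|^2\big)(-T_1)=O(e^{-T_1/2}).
\end{equation}
On the other hand, $F_\infty=|\dot\varphi|^2+(q-e^t)|\varphi|^2$ has derivative $-e^t|\varphi|^2$. It is integrable near $+\infty$ by Lemma~\ref{le:growth}. Hence $F_\infty(t)=\int_t^\infty e^{t'}|\varphi|^2\,\md t'$. The left side of \eqref{eq:Fsmall} is therefore at least $F_\infty(0)>0$, for every $T_1$. This is a contradiction.
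\end{proof}

The last case contains the low frequencies, where $\arg\nu$ need not be small.

\begin{prop}[The elliptic case]\label{prop:E}
Case {\rm(E)} does not occur.
\end{prop}

\begin{proof}
By \eqref{eq:ang2}, $-q\asymp N$ and $|b|\lesssim\varrho\sqrt N$. Choose a large constant $C_1$ and a small constant $c_1$, and put $y_1=c_1\sqrt N/\varrho\to\infty$. By \eqref{eq:G} and $\gamma\le\varrho$,
\[
 |Q-q|+|U-q|\le|q|/2\qquad\text{for }C_1\le y\le y_1 .
\]
For $y\gtrsim y_1$, \eqref{eq:G2} holds, and $\tilde U(y_1)<0$.

\emph{Step 1: the right side of the barrier.} Let $y_R>y_1$ be the largest zero of $U$. Using $U(y_R)=0$ we find
\[
 p=y_RU'(y_R)=Ay_R^2+|q|(1+o(1)),\qquad y_R^2U''(y_R)\lesssim p .
\]
We claim that there is $y^\flat\in(y_1,y_R)$, or possibly $y^\flat\asymp y_1$, at which $\tilde U<0$ and $D|\psi|^2<0$. If $p\to\infty$, this is Lemma~\ref{le:turning}. If $p$ is bounded, so are $q$, $by_R$ and $Ay_R^2$. With $t=x-\log y_R$, the functions $Q$, $U$ and $\tilde U$ then converge locally uniformly to $q+b_1e^t+A_1e^{2t}$, where $q<0\le A_1$. This limit vanishes at $t=0$, is negative for $t<0$, and tends to $+\infty$ as $t\to+\infty$. Lemma~\ref{le:ends} at a large fixed $t$ shows that the limit solution has non-zero flux. Lemma~\ref{le:growth} gives the point $y^\flat$.

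In either case $y^\flat\to\infty$, and $\Re Q<0$ on $[C_1,y^\flat]$, by the estimate above and \eqref{eq:majorant}. Hence
\begin{equation}\label{eq:decreasing}
 D|\psi|^2<0\quad\text{on }[C_1,y^\flat].
\end{equation}
We contradict this by starting from the left.

\emph{Step 2: the case $\varrho\gtrsim1$.} Here $N\to\infty$, and \eqref{eq:G} gives
\begin{equation}\label{eq:leftE}
 Q=\varrho^2(1+o(1))-N\frac y{1+y}(1+o(1))\qquad\text{for }y\le C_1 .
\end{equation}
It suffices to find $y^\sharp<C_1$ with $D|\psi|^2>0$ at $y^\sharp$ and $\Re Q<0$ on $[y^\sharp,C_1]$. Indeed, convexity then contradicts \eqref{eq:decreasing}.

If $\varrho$ is bounded, put $t=\log(Ny)$. Then $Q\to\varrho^2-e^t$ locally uniformly. By Lemma~\ref{le:frob}, applied at a very negative fixed $t$, the limit solution has non-zero flux. Lemma~\ref{le:growth} gives $y^\sharp\ge3\varrho^2/N$, and \eqref{eq:leftE} gives the sign of $\Re Q$.

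If $\varrho\to\infty$, we use the variable $Y=Ny/\varrho^2$, as in Remark~\ref{rmk:rescale}. For bounded $Y$ we have
\[
 \d_YU=-\varrho^2(1+o(1)),\qquad \d_Y^2U=o(\varrho^2),\qquad |D^jG|\lesssim\eta\varrho\,(Y+\delta_{j0}),
\]
the last by \eqref{eq:G}. Also $U(0)=\varrho^2+O(1)$. So $U$ has a zero at $Y_*=1+o(1)$, and Lemma~\ref{le:turning} applies with $\sa=\varrho$ and $p\asymp\varrho^2$. It gives $y^\sharp$. From there up to $Y=3$ we have $\Re Q\le-c\varrho^{4/3}+O(\varrho)<0$. Beyond $Y=3$ we use \eqref{eq:leftE}.

\emph{Step 3: the case $\varrho\to0$.} Now $\lambda_1+\frac14\gtrsim N$. We use that $\psi$ is holomorphic in $\Re\tau>0$, and follow the path
\[
 \tau=\varrho e^{x(t)},\qquad x(t)=t+i\vartheta(t),\qquad \log(\delta/N)\le t\le t_2 .
\]
Here $\delta$ is small, $\vartheta=\arg\nu$ for $t\le t_1$, and $\vartheta$ changes monotonically to $0$ on $[t_1,t_2]$, vanishing near $t_2$. We fix $t_1\geq\log C_1$ large. We then fix $t_2$ so large that $|\dot\vartheta|+|\ddot\vartheta|$ can be taken as small as we like.

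Along the path, $\ddot\psi-(\ddot x/\dot x)\dot\psi+\dot x^2Q\psi=0$. Since $|\dot x|\ge1$, this gives
\begin{equation}\label{eq:pathconvex}
 \d_t^2|\psi|^2\ge\big(-2\Re(\dot x^2Q)-\tfrac12|\ddot x|^2\big)|\psi|^2 .
\end{equation}
The first three terms of \eqref{eq:Q} are $o(N\min(1,e^t))$ on the path. For $t\le t_1$ we have $\dot x=1$ and $w=e^t/(1+e^t)\in(0,1)$, so
\[
 \Re Q\le-(\lambda_1+\tfrac14)w+o(Nw)<0 .
\]
For $t_1\le t\le t_2$ we have $Q=q(1+O(e^{-t_1})+o(1))$, with $q\le-c$. So the right side of \eqref{eq:pathconvex} is non-negative on the whole path.

At the initial point $\tau/\nu=\delta/N$, and Lemma~\ref{le:frob} gives
\[
 \Re\frac{D\psi}\psi=(\lambda_1+\tfrac12)\frac\delta N+O(\delta^2)+o(1)>0 .
\]
Therefore $D|\psi|^2>0$ at $y=e^{t_2}$, which contradicts \eqref{eq:decreasing}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:ODE}]
If Theorem~\ref{thm:ODE} failed, the sequence of Section~\ref{sec:potential} would have a subsequence in one of the cases of Lemma~\ref{le:cases}. Propositions~\ref{prop:N}--\ref{prop:E} exclude all of them. Theorem~\ref{thm:main} follows by scaling to $m=1$ and applying Lemma~\ref{le:ang}.
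\end{proof}

\subsection{Kerr--Newman changes}
Theorem~\ref{thm:main} also holds for the scalar wave equation on subextremal Kerr--Newman spacetimes, with a constant independent of the charge $e$. There $\mu=r^2-2r+a^2+e^2$ and $\e^2=1-a^2-e^2$, while $B$ and $\Lambda$ are unchanged, and $\kappa=\e/(r_+^2+a^2)\asymp\e$. In $\alpha$, in Proposition~\ref{prop:transform} and in $b$, the quantity $\nu+ak$ becomes $(1-e^2/2)\nu+ak$, with $\varrho$ in place of $\nu$ in $b$. The bound $\gamma<\e/2$ holds because $\eta\to0$. The only step that used more about $b$ than an upper bound on its size is the case $\lambda_1\le\varrho^2/100$ of Lemma~\ref{le:cases}. There \eqref{eq:ang} now gives $b\ge(2-e^2-a^2-\frac15-o(1))\varrho^2\ge\frac34\varrho^2$, as required.

\section{The modes at the photon orbit}\label{sec:photon}

In this section $a$ and $s$ are fixed, and constants may depend on them. By the symmetry $(a,k,\theta)\mapsto(-a,-k,\pi-\theta)$ we assume $a\ge0$. We have $r_0\in(1,3]$ and
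\begin{equation}\label{eq:photon}
 a=\tfrac12\sqrt{r_0}\,(3-r_0),\qquad \e=\tfrac12(r_0-1)\sqrt{4-r_0}.
\end{equation}
Put $\Omega=(r_0^{3/2}+a)^{-1}$, so that $a\Omega<1/2$.

\begin{lemma}\label{le:rate}
We have $\gph<\kappa/2$.
\end{lemma}

\begin{proof}
Put $d=r_0-1\in(0,2]$. Since $\kappa=\e/(2+2\e)$, \eqref{eq:photon} shows that the claim is equivalent to
\[
 \big(4+(5-2\sqrt3)d+d^2\big)\sqrt{3-d}>4\sqrt3 .
\]
As $5-2\sqrt3>3/2$, the square of the left side is at least
\[
 (16+12d+8d^2)(3-d)=48+d(20+12d-8d^2)>48 .\qedhere
\]
\end{proof}

We take $k=-n$ with $n\to\infty$, and $\s=n\Omega+z$ with $z$ in a fixed disc.

\begin{lemma}\label{le:eigenvalue}
For large $n$, $\Lambda$ has an eigenvalue, holomorphic in $z$ and with a bounded eigenfunction, such that uniformly in $z$
\[
 \lambda=(a\s+k)^2+n\sqrt{1-a^2\Omega^2}+o(n).
\]
\end{lemma}

\begin{proof}
Expanding \eqref{eq:Lambda} gives $\Lambda=(a\s+k)^2+\Lambda_z$, where
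\[
 \Lambda_z=-\frac1{\sin\theta}\d_\theta\sin\theta\,\d_\theta+\frac{(n\cos\theta+s)^2}{\sin^2\theta}-s^2-a^2\s^2\cos^2\theta+2sa\s\cos\theta .
\]
The Friedrichs realization of $\Lambda_0$ is self-adjoint. Its potential is at least $\frac12n^2\cos^2\theta-C$, with a non-degenerate well at $\theta=\pi/2$. By the harmonic approximation \cite{Si83}, its two lowest eigenvalues are $n\sqrt{1-a^2\Omega^2}\,(2j+1+o(1))$ for $j=0,1$. The difference $\Lambda_z-\Lambda_0$ is a function of size $O(n\cos^2\theta+1)$. As a form it is therefore bounded by $Cn^{-1}(\Lambda_0+Cn)$. By analytic perturbation theory \cite[Chapter VII]{Ka76}, the lowest eigenvalue continues holomorphically and moves by $O(1)$. Its eigenfunction lies in the form domain, and is thus the regular solution at both poles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hod}]
Put $\nu_0=2n\Omega$ and $\tau=\nu_0y=\nu_0e^x$. Inserting Lemma~\ref{le:eigenvalue} into \eqref{eq:Q} gives
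\begin{equation}\label{eq:Qexp}
 Q=\nu_0^2\,\sq(y)+\nu_0\big(zg_1(y)+g_0(y)+o(1)\big).
\end{equation}
The remainder is uniform, and its first two $D$-derivatives are $o(y(1+y)^{-2})$. The function $g_0$ is a real multiple of $y/(1+y)$, and by \eqref{eq:photon}
\begin{align*}
 \sq&=1+\Big(2-\frac a\Omega\Big)y+\e^2y^2-\frac{r_0^3y}{4(1+y)}
 =\big(1-(r_0-1)y\big)^2\,\frac{4+(4-r_0)y}{4(1+y)},\\
 g_1&=4(1+y)+\frac{ar_0^{3/2}y}{1+y}+\frac{r_0^3y}{2(1+y)^2}.
\end{align*}
Thus $\sq$ vanishes only at $y_0=e^{x_0}=1/(r_0-1)$, and
\[
 \sq=\tfrac34(x-x_0)^2+O(|x-x_0|^3),\qquad g_1(y_0)=\frac{r_0(r_0+3)}{r_0-1}=\frac{\sqrt3}{2\gph}.
\]
With $t=\sqrt{\nu_0}(x-x_0)$ we get, locally uniformly,
\[
 Q/\nu_0\to\tfrac34t^2+E,\qquad E=zg_1(y_0)+g_0(y_0).
\]
Let $z_0$ be the point where $E=-i\sqrt3/2$, so that $\Im z_0=-\gph$. By Lemma~\ref{le:rate} we may restrict $z$ to a closed disc around $z_0$ on which $-\kappa/2<\Im z<0$ and $|\Im z|\le\frac32\gph$. Then \eqref{eq:strip} holds.

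Let $\psi_+$ be the function of Proposition~\ref{prop:transform}. Let $\psi_-$ be the solution for which $\tau^{i\nu}\psi_-$ is holomorphic at $0$ with value $1$. Both depend holomorphically on $z$. We apply Lemma~\ref{le:LG} to them, at a point where $|t|$ is large and fixed. On the corresponding half line, \eqref{eq:Qexp} gives
\[
 2|\Im\sqrt Q|=\frac{|\Im z|\,g_1+o(1)}{\sqrt\sq}\big(1+O(t^{-2})\big).
\]
The function $|\Im z|g_1/\sqrt\sq$ is at most $\frac32|x-x_0|^{-1}+C$ near $x_0$. It tends to $4|\Im z|<1$ as $x\to-\infty$ and to $4|\Im z|/\e<1$ as $x\to+\infty$. So at a point $x'$, with rescaled coordinate $t'$,
\[
 \cG\lesssim|t'/t|^{7/4}\ \text{ if }|x'-x_0|\le1,\qquad \cG\lesssim\nu_0^{7/8}e^{\beta|x'|}\ \text{ otherwise},
\]
for some $\beta<1$. The other factor in the integral $\cE$ is $O(|t'|^{-3})\,\md t'$ in the first region and $O(\nu_0^{-1}e^{-|x'|})\,\md x'$ in the second. Thus $\cE\lesssim t^{-2}+\nu_0^{-1/8}$, and
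\begin{equation}\label{eq:weberbc}
 \frac{\d_t\psi_\pm}{\psi_\pm}=\pm i\sqrt{\tfrac34t^2+E}\,\big(1+O(t^{-2})+o(1)\big)\qquad\text{for large }\pm t .
\end{equation}

Normalize $\psi_\pm$ to be $1$ at $t=\pm t_1$, for a large fixed $t_1$. By Montel's theorem a subsequence converges, locally uniformly in $z$ and in $C^1_{\rm loc}$ in $t$. The limits $\varphi_\pm$ solve Weber's equation $\ddot\varphi+(\frac34t^2+E)\varphi=0$ and satisfy \eqref{eq:weberbc} without the term $o(1)$.

At each end, this equation has an outgoing solution asymptotic to $|t|^{-1/2+iE/\sqrt3}e^{i\sqrt3t^2/4}$, which satisfies \eqref{eq:weberbc}, and an incoming one. The modulus of the ratio of incoming to outgoing is comparable to $|t|^{-|\Im z|/\gph}\ge|t|^{-3/2}$. An incoming component would therefore violate the bound $O(t^{-2})$. So $\varphi_\pm$ is outgoing as $t\to\pm\infty$.

The Wronskian of the two outgoing solutions is a non-vanishing multiple of $1/\Gamma(\frac12-iE/\sqrt3)$, which has an isolated zero at $z_0$. By Hurwitz's theorem, the Wronskian of $\psi_+$ and $\psi_-$ has zeros $z_n\to z_0$ along the subsequence. By Proposition~\ref{prop:transform}(iii), $\s=n\Omega+z_n$ is a quasinormal frequency, and $\Im\s\to-\gph$. Together with Lemma~\ref{le:rate} this proves the theorem.
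\end{proof}

\end{document}
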